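\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\id}{id}
\newcommand{\DD}{\Diff_D}
\newcommand{\Dco}{\Diff_{\mathrm{co}}}
\newcommand{\Dbar}{\overline{\Diff}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\sse}{\subseteq}

\begin{document}

\title[The compact-open topology for diffeomorphism groups]
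{The compact-open topology for diffeomorphism groups, and smoothing theory in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The diffeomorphism group of a closed manifold $M$ carries the $D$-topology, which is the usual $C^\infty$ topology, and the much coarser compact-open topology.
We prove that the compact-open topology is locally contractible, and that there is a homotopy fibre sequence
$\cB(TM)\to\DD(M)\to\Dco(M)$, where $\cB(TM)$ consists of the bounded fibrewise diffeomorphisms of the tangent bundle.
Both results hold in every dimension.
For $\dim M\neq4$, we show that $\Dco(M)$ is weakly equivalent to a union of components of the homeomorphism group, so that the sequence is a form of classical smoothing theory.
In dimension four, where the classical theory does not apply, it shows that the difference between the two topologies still depends only on the tangent bundle.
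The main tool is an explicit smooth deformation which halves the displacement of every $C^0$-small diffeomorphism.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A basic way to study the diffeomorphisms of a closed $n$-manifold $M$ is to compare them with its homeomorphisms.
The smoothing theory of Morlet, Burghelea--Lashof~\cite{BL} and Kirby--Siebenmann~\cite{KS} says that for $n\neq4$ the difference is local.
More precisely, the homotopy fibre of $\Diff(M)\to\Homeo(M)$ is the space of sections of a bundle associated to $TM$, with fibre $\Omega(\mathrm{Top}(n)/\mathrm{O}(n))$.
This theory does not apply in dimension four, where gauge theory detects differences of another kind~\cite{Ru}.
Now passing from diffeomorphisms to homeomorphisms takes two steps: we first forget derivatives in the topology, and then enlarge the group.
What does each step do to the homotopy type?

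In this paper, we show that the first step is local in \emph{every} dimension, and that for $n\neq4$ the second step only adds components.
We write $\DD(M)$ for the diffeomorphism group with the $D$-topology, the finest topology in which smooth families are continuous.
We write $\Dco(M)$ for the same group with the compact-open topology.

There are several reasons to study these groups together.
First, Christensen, Sinnamon and Wu~\cite{CSW} compared the $D$-topology with the classical topologies on function spaces, in preparation for the homotopy theory of diffeological spaces~\cite{CW}.
They showed that $\DD(M)$ has the $C^\infty$ topology, and that the compact-open topology on a function space is almost always strictly coarser than the $D$-topology.
Our main theorem identifies the homotopy theoretic difference for diffeomorphism groups.

Second, \v{C}ernavski\u{\i}~\cite{Ce} and Edwards--Kirby~\cite{EK} proved that $\Homeo(M)$ is locally contractible.
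Gauld~\cite{Ga} proved this for the group of PL homeomorphisms with the compact-open topology, and Geoghegan and Haver~\cite{GH} compared that group with $\Homeo(M)$ outside dimension four.
These are the closest precedents for Section~\ref{se:co}.
The torus trick of~\cite{EK} does not preserve smoothness, and we know of no earlier treatment of the smooth case.

Finally, one would like some form of smoothing theory for closed $4$-manifolds.
Our results provide one for diffeomorphism groups, with $\Homeo(M)$ replaced by the closure $\Dbar(M)$ of $\Diff(M)$ in it.

\medskip

The paper is organized as follows.

In Section~\ref{se:background}, we fix notation and recall some facts about simplicial groups.

In Section~\ref{se:co}, we construct a canonical smooth isotopy which starts at any $C^0$-small diffeomorphism and converges uniformly to the identity at an exponential rate (Theorem~\ref{th:squeeze}).
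We deduce that $\Dco(M)$ is locally contractible (Corollary~\ref{cor:lc}) and weakly equivalent to $\Dbar(M)$ (Theorem~\ref{th:closure}).
For $n\neq4$, it is therefore weakly equivalent to the group of homeomorphisms which are isotopic to diffeomorphisms (Corollary~\ref{cor:homeo}).

Section~\ref{se:local} proves the main theorem (Theorem~\ref{th:main}): \emph{for every closed manifold $M$, there is a homotopy fibre sequence}
\[
\cB(TM)\longrightarrow\DD(M)\longrightarrow\Dco(M),
\]
\emph{where $\cB(TM)$ is the group of diffeomorphisms of $TM$ which preserve each fibre and move vectors a bounded distance.}
In particular, the fibre is the same for any two homotopy equivalent closed oriented $4$-manifolds (Corollary~\ref{cor:four}).

The appendix proves the isotopy extension theorem with linear $C^0$ control on which Section~\ref{se:local} rests (Theorem~\ref{th:extension}).

\medskip

Several ideas are borrowed.
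Building a new homeomorphism by patching together conjugates of $f$ and $f^{-1}$ goes back to \v{C}ernavski\u{\i} and to the wrapping constructions of Edwards and Siebenmann; see~\cite{Ce,Si}.
Our patches resemble the zigzags of~\cite{EM}.
The use of paths of shrinking automorphisms, and their relation to bounded automorphisms of Euclidean space, come from controlled topology~\cite{HTW,WW}.
The last step of Section~\ref{se:local} is Gromov's argument for flexible sheaves~\cite{Gr}.
The new ingredient is Proposition~\ref{pr:contract}, in which the conjugating maps expand as strongly as we wish while the number of factors stays bounded.

Throughout, $M$ is a closed connected smooth manifold of dimension $n\geq1$, and smooth means $C^\infty$.

\section{Background on diffeomorphism groups}\label{se:background}

Embed $M$ in some $\R^m$ and give it the induced Riemannian metric, with distance $d$ and open balls $B(x,r)$.
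Let $\pi$ be the nearest point retraction of a tubular neighbourhood onto $M$.
If $W$ is a subset of a Riemannian manifold $V$, the \textbf{displacement} of $f:W\to V$ is
\[
|f|=\sup_{x\in W}d(f(x),x).
\]
For homeomorphisms, $|fg|\leq|f|+|g|$ and $|f^{-1}|=|f|$.
The metric $d(f,g)=|fg^{-1}|$ defines the compact-open topology on the topological group $\Homeo(M)$ and on its subgroups $\Dco(M)\sse\Dbar(M)$.

A family of maps $f_p$ is \textbf{smooth} if $(p,x)\mapsto f_p(x)$ is smooth.
By~\cite[Corollaries~4.14 and~4.15]{CSW}, the $D$-topology on $\Diff(M)$ is the $C^\infty$ topology.

\begin{example}\label{ex:spheres}
The diffeomorphisms supported in a coordinate ball form a contractible subgroup of $\Dco(M)$, since we can shrink their supports by conjugating with dilations.
For $M=S^6$ and $M=S^4$, the inclusion of this subgroup is not null-homotopic for the $D$-topology~\cite{Mi,Wa}.
So $\DD(M)\to\Dco(M)$ need not be a weak equivalence.
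The case of $S^6$ also shows that arbitrarily small diffeomorphisms need not be smoothly isotopic to the identity.
\end{example}

We will use simplicial groups, for which~\cite{May} is a reference.
Ours all have the form $k\mapsto X(\Delta^k)$, where $X(P)$ is a group of families parametrized by a compact manifold with corners $P$.
We need the following standard facts.

\begin{enumerate}[(S1)]
\item Simplicial groups are Kan complexes, and a homomorphism whose image contains the identity component is a Kan fibration.
\item A natural map $X(P)\to Y(P\times[0,1])$ induces a simplicial homotopy between its two ends, by restriction to the graphs of affine maps $\Delta^k\to[0,1]$.
\item A simplex $f$ in the identity component is the end of a family over $\Delta^k\times[0,1]$ which starts at the identity.
Indeed, if $v$ is a vertex of $\Delta^k$ and $e$ is an edge from the identity to $f(v)$, we can take $f(v+u(p-v))f(v)^{-1}e(u)$.
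\item Let $\Sing^\infty\Diff(M)$ be the simplicial group of smooth families of diffeomorphisms.
Its inclusion in the singular complex $\Sing\DD(M)$ is a weak equivalence.
\end{enumerate}

Fact (S4) is the usual smoothing of singular simplices.
It holds for open subsets of a Fr\'echet space, by subdivision and convexity, and $\Diff(M)$ is a smooth retract of the open set $\{f\in C^\infty(M,\R^m)\mid\pi f\in\Diff(M)\}$.

\begin{definition}
Let $E$ be a Euclidean vector bundle over a closed manifold.
The simplicial group $\cB(E)$ of \textbf{bounded fibrewise diffeomorphisms} has as $k$-simplices the smooth families $g_p$, $p\in\Delta^k$, of diffeomorphisms of $E$ which preserve each fibre and satisfy $\sup_{p,v}\|g_p(v)-v\|<\infty$.
For $E=\R^n$ over a point, we write $\cB_n$.
\end{definition}

Thus $\cB(TM)$ is the space of sections of a bundle over $M$ with fibre $\cB_n$.
It does not depend on the metric.

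\section{The compact-open topology}\label{se:co}

Conjugating a small diffeomorphism by an expanding map makes it smaller.
A closed manifold has no expanding diffeomorphisms, but we will see that it has formal products of locally defined ones, and that these serve equally well.

\subsection{Words of smooth maps}

Let $V$ be $M$ or a Euclidean space.
For $U\sse V$ open, let $F(U)$ be the free group on the set of smooth maps $U\to V$, and write $[\alpha]$ for the generator corresponding to $\alpha$.
Restriction of maps induces homomorphisms between these groups.

\begin{definition}
A \textbf{word} on $V$ is a family $w_U\in F(U)$, compatible with restriction, indexed by the non-empty open sets of diameter at most some $r>0$.
We allow $r$ to be decreased at will.
The \textbf{letters} of $w$ are the maps occurring in the reduced expressions for the $w_U$, and the \textbf{length} of $w$ is the supremum of the lengths of these expressions.

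The word is \textbf{regular}, with constants $L$ and $\Lambda$, if its length is at most $L$ and each letter $\alpha$ is an injective local diffeomorphism with $\|(d\alpha)^{-1}\|\leq\Lambda$.

A \textbf{homotopy of words} is defined in the same way, using smooth maps $U\times[0,1]\to V$.
It is regular if the above conditions hold for the maps $\alpha_s=\alpha(\cdot,s)$, uniformly in $s$.
\end{definition}

Words form a group. Its unit is the empty word $1$, which is different from $[\id]$.
To give a word, it is enough to give elements on the members of an open cover with positive Lebesgue number which agree on overlaps.
If $w$ is a homotopy and $\mu:V\to[0,1]$ is smooth, then replacing each letter $\alpha$ by $x\mapsto\alpha(x,\mu(x))$ gives a word $w_\mu$.
Constant functions give the words $w_s$.

When $V=M$, we can decrease $r$ so that all letters are restrictions of finitely many maps to relatively compact subsets of their domains.
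So in this case a word or homotopy is regular, for small $r$, as soon as all the maps $\alpha$ or $\alpha_s$ are local diffeomorphisms.

\begin{lemma}\label{le:eval}
Let $w$ be a regular word on $V$ with constants $L$ and $\Lambda$.
There is a $\delta>0$ such that each homeomorphism $f$ of $V$ with $|f|<\delta$ determines a homeomorphism $w(f)$ of $V$, with the following properties.
\begin{enumerate}[(a)]
\item If $w_{B(x,r/2)}=[\alpha_1]^{e_1}\cdots[\alpha_l]^{e_l}$ is reduced, with $e_i=\pm1$, then on $B(x,r/4)$
\begin{equation}\label{eq:eval}
w(f)=(\alpha_1^{-1}f^{e_1}\alpha_1)\circ\cdots\circ(\alpha_l^{-1}f^{e_l}\alpha_l).
\end{equation}
\item $|w(f)|\leq L\Lambda|f|$.
\item For a regular homotopy, $\delta$ is independent of $s$, and $w_s(f_p)$ is a smooth family of diffeomorphisms whenever $f_p$ is.
If $V=M$, then $(f,s)\mapsto w_s(f)$ is continuous for the compact-open topology.
\end{enumerate}
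If all letters take values in a compact subset of an open set $W$, then $f$ need only be an embedding $W\to V$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a letter defined on $U$, and suppose that $B(z,a)\sse U$ with $a>\Lambda|f|$.
A shortest path from $\alpha(z)$ to $f^{\pm1}\alpha(z)$ lifts through $\alpha$ to a path from $z$ of length at most $\Lambda|f|$.
Since $\alpha$ is injective, $\alpha^{-1}f^{\pm1}\alpha(z)$ is defined, and it lies within $\Lambda|f|$ of $z$.

It follows that a composite as in~\eqref{eq:eval}, formed from an expression over $U$, is defined at $z$ whenever $B(z,a)\sse U$ for some $a>l\Lambda|f|$.
It moves $z$ by at most $l\Lambda|f|$.
Its value at $z$ is unchanged if we restrict the letters to $B(z,a)$, or cancel an adjacent pair of inverse generators.

Take $\delta=r/(10L\Lambda)$.
If $z$ lies in $B(x,r/4)$ and in $B(x',r/4)$, then the two composites at $z$ can both be computed from $w_{B(z,r/4)}$, so they agree.
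Thus (a) defines a map $w(f)$ satisfying (b), and the same formula shows that $w^{-1}(f)$ is its inverse.
The formula is jointly continuous in $(f,s,z)$, and it is smooth in smooth families by the inverse function theorem.
This gives (c).

For the last claim, the formula only applies $f$ and $f^{-1}$ at values of letters.
By Brouwer's fixed point theorem, an embedding of $W$ with small enough displacement has any given compact subset of $W$ in its image.
So it is enough to decrease $\delta$.
\end{proof}

Note that $[\id](f)=f$, that $1(f)=\id$, and that $w(\id)=\id$.

A map $\R\to\R$ cannot stay close to the identity while having a small derivative.
A word can.

\begin{lemma}\label{le:slow}
For each $m$ there is an $L$ with the following property.
For every $\rho>0$ there is a word on $\R^m$, of length at most $L$ and with exponent sum $1$, all of whose letters $y$ are $\frac12$-Lipschitz and satisfy $\|y(x)-x\|\leq\rho$.
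\end{lemma}

\begin{proof}
First let $m=1$.
Choose a smooth $\lambda:\R\to[0,1]$ which is $0$ on $(-\infty,\frac13]$ and $1$ on $[\frac23,\infty)$, and an integer $N\geq2\max|\lambda'|$.
For each integer $i$, consider the following functions on $I_i=(i-\frac13,i+\frac43)$:
\[
a_j(x)=i+\frac{j+\lambda(x-i)}{N},\qquad b_j(x)=i+\frac jN .
\]
Put
\[
u^i=[a_{N-1}][b_{N-1}]^{-1}\cdots[a_1][b_1]^{-1}[a_0]\in F(I_i).
\]
Where $\lambda(x-i)=0$, we have $a_j=b_j$, so $u^i$ reduces to the constant letter $[i]$.
Where $\lambda(x-i)=1$, we have $a_j=b_{j+1}$, so $u^i$ reduces to $[i+1]$.
Hence $u^i$ and $u^{i+1}$ agree on $I_i\cap I_{i+1}$, and there are no other overlaps.
We obtain a word of length less than $2N$ and exponent sum $1$, whose letters are $\frac12$-Lipschitz and within $2$ of the identity.

For sets $X$ and $Y$, the rule
\[
\Big(\prod_i[x_i]^{e_i},\ \prod_j[y_j]^{e'_j}\Big)\longmapsto\prod_i\Big(\prod_j[(x_i,y_j)]^{e'_j}\Big)^{e_i}
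\]
is a well-defined map from the product of the free groups on $X$ and $Y$ to the free group on $X\times Y$.
It is natural in $X$ and $Y$, and it multiplies exponent sums.
Apply it repeatedly to $u^{i_1},\dots,u^{i_m}$, and regard a tuple of letters as their product map on $I_{i_1}\times\cdots\times I_{i_m}$.
By naturality, the results agree on overlaps.
They define a word on $\R^m$ of length at most $L=(2N)^m$, whose letters are $\frac12$-Lipschitz and within $2\sqrt m$ of the identity.
Finally, replace each letter $y$ by $x\mapsto c\,y(x/c)$, where $c=\rho/(2\sqrt m)$.
\end{proof}

\subsection{The compact-open topology is locally contractible}

\begin{proposition}\label{pr:contract}
For every $\kappa>0$ there is a regular homotopy of words $w$ on $M$ such that $w_0=[\id]$ and $|w_1(f)|\leq\kappa|f|$ whenever $|f|$ is small enough.
Its letters can be taken to have arbitrarily small displacement.
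\end{proposition}

\begin{proof}
Let $L$ be as in Lemma~\ref{le:slow} for the ambient space $\R^m$, and fix $K\geq\max(1,2L/\kappa)$.
Take the word from that lemma, with $\rho$ to be chosen.
Restrict it to $M$, and replace each letter $y$ by
\[
\alpha(x,s)=\pi\big(x+(k-1)(x-y(x))\big),\qquad k=1+s(K-1).
\]
The point $q$ at which $\pi$ is evaluated lies within $K\rho$ of $x$.
So for small $\rho$ these maps are defined and have small displacement.
The substitution commutes with restriction, so it gives a homotopy of words $w$ of length at most $L$.
At $s=0$ each letter is the inclusion. As the exponent sum is $1$, we get $w_0=[\id]$.

For a unit vector $v\in T_xM$, we have
\[
d\alpha_s(v)=d\pi_q\big(kv-(k-1)\,dy(v)\big).
\]
Since $d\pi_x$ is the orthogonal projection onto $T_xM$, the same expression with $d\pi_x$ in place of $d\pi_q$ has norm at least $k-\frac{k-1}2=\frac{k+1}2$.
Choose $\rho$ so small that $\|d\pi_q-d\pi_x\|\leq1/(4K)$ whenever $x\in M$ and $\|q-x\|\leq K\rho$.
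Then $\|d\alpha_s(v)\|\geq k/2$.
Therefore $w$ is regular, and $w_1$ is regular with constants $L$ and $2/K$.
By Lemma~\ref{le:eval}(b), $|w_1(f)|\leq(2L/K)|f|\leq\kappa|f|$.
\end{proof}

\begin{theorem}\label{th:squeeze}
There are constants $\delta>0$ and $C\geq1$ and a continuous map
\[
H:\{f\in\Homeo(M)\mid|f|<\delta\}\times[0,\infty]\to\Homeo(M)
\]
such that:
\begin{enumerate}
\item $H(f,0)=f$ and $|H(f,t)|\leq C\,2^{-t}|f|$; in particular, $H(f,\infty)=\id$;
\item if $f_p$ is a smooth family of diffeomorphisms, then so is $H(f_p,t)$, jointly in $p$ and $t\in[0,\infty)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $w$ from Proposition~\ref{pr:contract} with $\kappa=\frac12$. It is regular with constants $L$ and $2$.
Take $\delta$ from Lemma~\ref{le:eval}, and write $Tf=w_1(f)$, so that $|Tf|\leq|f|/2$.
Let $\beta:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$.
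Define
\[
H(f,t)=w_{\beta(t-j)}(T^jf)\qquad\text{for }j\leq t\leq j+1,\quad j=0,1,2,\dots,
\]
and $H(f,\infty)=\id$.
On $[j,j+1]$ we have $|H(f,t)|\leq2L\,2^{-j}|f|$.
This gives (1) with $C=4L$, and also continuity at $t=\infty$.
The remaining claims follow from Lemma~\ref{le:eval}(c).
\end{proof}

\begin{corollary}\label{cor:lc}
The groups $\Dco(M)$ and $\Dbar(M)$ are locally contractible.
For $\eps\leq\delta$, the $\eps$-ball about the identity contracts within the $C\eps$-ball, keeping the identity fixed.
\end{corollary}

\begin{proof}
The homotopy $H$ preserves $\Diff(M)$, and hence its closure.
\end{proof}

\begin{remark}
Theorem~\ref{th:squeeze} includes the \v{C}ernavski\u{\i}--Edwards--Kirby theorem for closed smooth manifolds.
By Example~\ref{ex:spheres}, smoothness of $H$ at $t=\infty$ cannot be achieved in general.
\end{remark}

\subsection{Relationship with the homeomorphism group}

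The next lemma says that a sufficiently good smooth approximation to a continuous family can always be improved.
Distances between families are suprema over the parameter.

\begin{lemma}\label{le:improve}
For each $k$ there are $\delta_k>0$ and $C_k\geq1$ with the following property.
Let $\sigma:\Delta^k\to\Dbar(M)$ be continuous, and let $f:\Delta^k\to\Diff(M)$ be smooth, with $d(f,\sigma)\leq\eps$ and $0<\eps\leq\delta_k$.
Then there is a smooth homotopy, staying within $C_k\eps$ of $\sigma$, from $f$ to a family within $\eps/2$ of $\sigma$.
\end{lemma}

\begin{proof}
Put $C_k=(3C)^{k+1}$, $\delta_k=\delta/(3C_k)$ and $\eta=\eps/(4C_k)$.
Choose a finite open cover $\{O_a\}$ of $\Delta^k$ of multiplicity at most $k+1$, and diffeomorphisms $g_a$ with $d(g_a,\sigma(p))\leq\eta$ for $p\in O_a$.
Choose smooth functions $\lambda_a:\Delta^k\to[0,1]$, supported in $O_a$, such that the sets $\lambda_a^{-1}(1)$ cover $\Delta^k$.
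Fix $\tau>0$ with $C2^{-\tau}\delta\leq\eta$.

For each $a$ in turn, deform the current family $f$ over $O_a$ by
\[
H\big(f_pg_a^{-1},\,s\tau\lambda_a(p)\big)\,g_a,\qquad0\leq s\leq1,
\]
and leave it fixed elsewhere.
If the error $d(f_p,\sigma(p))$ is $e$ before this step, then during the step it is at most
\[
C\,2^{-s\tau\lambda_a(p)}(e+\eta)+\eta\leq3C\max(e,\eta).
\]
Each $p$ is affected by at most $k+1$ steps, so the error never exceeds $C_k\eps$.
In particular $|f_pg_a^{-1}|<\delta$ each time $H$ is used.
After a step with $\lambda_a(p)=1$, the error at $p$ is at most $2\eta$.
The later steps increase it to at most $2\eta C_k=\eps/2$.
Reparametrize the steps to be stationary near their ends, and concatenate them.
\end{proof}

Let $\cP(M)$ be the simplicial group of smooth families $f_{p,t}\in\Diff(M)$, for $p\in\Delta^k$ and $t\in[0,\infty)$, such that $\sup_p|f_{p,t}|\to0$ as $t\to\infty$.

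\begin{theorem}\label{th:closure}
Evaluation at $t=0$ gives a homotopy fibre sequence
\[
\cP(M)\to\DD(M)\to\Dco(M),
\]
and the inclusion $\Dco(M)\to\Dbar(M)$ is a weak equivalence.
\end{theorem}

\begin{proof}
Let $X$ be $\Dco(M)$ or $\Dbar(M)$.
Let $\cE(X)$ be the simplicial group of continuous maps $\Delta^k\times[0,\infty]\to X$ which restrict to smooth families of diffeomorphisms on $\Delta^k\times[0,\infty)$.
The reparametrizations
\[
t\mapsto\frac{ut}{1+(1-u)t},\qquad0\leq u\leq1,
\]
extend continuously to $t=\infty$, jointly in $(u,t)$.
They deform $\cE(X)$ onto the subgroup $\Sing^\infty\Diff(M)$ of families which are constant in $t$, keeping the value at $t=0$ fixed.

We claim that evaluation at $\infty$ is a surjection $\cE(X)\to\Sing X$.
Given $\sigma:\Delta^k\to X$, contract $\Delta^k$ to a point to find simplices $\sigma_0,\dots,\sigma_l=\sigma$, with $\sigma_0$ constant and $d(\sigma_i,\sigma_{i+1})\leq\delta_k/2$.
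There is a smooth family within $\delta_k/2$ of $\sigma_0$.
By Lemma~\ref{le:improve} and induction, there is one within $\delta_k/2$ of each $\sigma_i$.
Now apply the lemma to $\sigma$ with $\eps=2^{-j}\delta_k$, for $j=1,2,\dots$.
Concatenating the homotopies smoothly gives a simplex of $\cE(X)$ which ends at $\sigma$, as claimed.

So for both choices of $X$ we have an exact sequence
\[
1\to\cP(M)\to\cE(X)\to\Sing X\to1 .
\]
The first assertion follows from (S1) and (S4).
The second follows by comparing the two long exact sequences of homotopy groups.
\end{proof}

\begin{corollary}\label{cor:homeo}
If $n\neq4$, then $\Dco(M)\to\Homeo(M)$ is injective on $\pi_0$ and an isomorphism on $\pi_k$ for all $k\geq1$.
\end{corollary}

\begin{proof}
For $n\leq3$, every homeomorphism is a uniform limit of diffeomorphisms~\cite{Mun}.
For $n\geq5$, a homeomorphism is such a limit if and only if it is isotopic to a diffeomorphism~\cite[Theorem~1]{Mu}.
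In both cases $\Dbar(M)$ is a union of path components of $\Homeo(M)$.
\end{proof}

\begin{corollary}\label{cor:pi0}
In every dimension, for $0<\eps\leq\delta$, the smooth isotopy classes which contain a diffeomorphism with $|f|<\eps$ form a normal subgroup of $\pi_0\DD(M)$.
This subgroup is independent of $\eps$, and the quotient is $\pi_0\Dco(M)$.
\end{corollary}

\begin{proof}
By Theorem~\ref{th:squeeze}, these classes form the image of $\pi_0\cP(M)$.
\end{proof}

\section{The difference between the two topologies}\label{se:local}

By Theorem~\ref{th:closure}, it remains to identify $\cP(M)$.
We begin by localizing it.

\begin{definition}
Let $A$ be a compact subset of $V$, where $V$ is $M$ or $\R^n$.
A \textbf{vanishing family near $A$} is a smooth family of embeddings $f_{p,t}:W\to V$, defined on an open neighbourhood $W$ of $A$ for $t\geq t_0$, such that $\sup_p|f_{p,t}|\to0$ as $t\to\infty$.
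Two such families are identified if they agree after shrinking $W$ and increasing $t_0$.
Taking $p\in\Delta^k$, we obtain a simplicial group $\cS(A)$ under composition.
\end{definition}

The group $\cS(A)$ is invariant under diffeomorphisms of neighbourhoods of $A$.
The natural map $\cP(M)\to\cS(M)$ is a weak equivalence.
Indeed, $\cS(M)$ is the colimit of copies of $\cP(M)$ along the shift $f_{p,t}\mapsto f_{p,t+1}$, which is homotopic to the identity.

We call a contravariant functor $X$ from compact subsets of $M$ to simplicial groups a \textbf{flexible sheaf} if $X(\emptyset)$ is trivial,
\[
X(A\cup A')=X(A)\times_{X(A\cap A')}X(A')
\]
for all $A$ and $A'$, and all restriction maps are Kan fibrations.

\begin{proposition}\label{pr:flexible}
The functor $\cS$ is a flexible sheaf on $M$.
\end{proposition}

\begin{proof}
Vanishing families near $A$ and $A'$ which agree near $A\cap A'$ can be glued after shrinking their domains.
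On a smaller neighbourhood of $A\cup A'$, the glued maps are injective on all sets of some fixed diameter.
So they are injective once their displacement is small.
This proves the gluing condition.

By (S1), it now suffices to extend each simplex $f$ in the identity component of $\cS(A)$ to a simplex of $\cS(M)$.
By (S3), there is a vanishing family $f_{p,t,u}$, $0\leq u\leq1$, from the identity to $f$.
Choose a smooth function $a:\R\to[0,1]$ which is $0$ near the even integers and $1$ near the odd integers.
Consider the isotopies
\[
f'_{p,t,u}=f_{p,t,\,a(t)+u(1-a(t))}\,f_{p,t,\,a(t)}^{-1},\qquad f''_{p,t,u}=f_{p,t,\,ua(t)},
\]
which are defined on a fixed neighbourhood $W$ of $A$ for large $t$.
Both start at the inclusion, and $f=f'f''$ at $u=1$.

The isotopy $f''$ is stationary when $t$ is near an even integer.
For each large even $j$, apply Theorem~\ref{th:extension} to it, with parameter space $\Delta^k\times[j,j+2]$.
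The resulting families of diffeomorphisms are the identity for $t$ near $j$ and $j+2$, so they fit together smoothly.
They agree with $f''_{p,t,1}$ on a neighbourhood of $A$ which is independent of $j$, and their displacements tend to zero.
So they define an extension of $f''_{p,t,1}$ to $\cS(M)$.
The same argument with odd $j$ extends $f'_{p,t,1}$, and the product extends $f$.
\end{proof}

Next we compute $\cS$ on convex sets.
For a map $f$ between subsets of a vector space, write $R_sf(x)=s^{-1}f(sx)$, so that $|R_sf|=|f|/s$.

\begin{lemma}\label{le:convex}
If $A\sse\R^n$ is compact and convex and contains $0$, then $\cS(A)\to\cS(\{0\})$ is a weak equivalence.
\end{lemma}

\begin{proof}
Let $0<c<1$.
The restriction $\cS(A)\to\cS(cA)$, followed by the isomorphism $R_c:\cS(cA)\to\cS(A)$, is homotopic to the identity through the maps $R_s$, $c\leq s\leq1$.
So this restriction is a weak equivalence.
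Finally, $\cS(\{0\})$ is the filtered colimit of the $\cS(cA)$.
\end{proof}

\begin{lemma}\label{le:bounded}
The homomorphism $\cB_n\to\cS(\{0\})$ sending $g$ to the family $R_tg$ is a weak equivalence.
\end{lemma}

\begin{proof}
For $b\geq1$, let $\cU_b$ be the simplicial group of smooth families $f_{p,t}\in\Diff(\R^n)$, $t\geq b$, for which $\sup_p|f_{p,t}|$ is bounded and tends to zero.
Let $\cU$ be the colimit of the $\cU_b$ under restriction, and let $D$ be the closed unit ball.
Our map is the composite
\[
\cB_n\to\cU\to\cS(D)\to\cS(\{0\}).
\]
The last map is a weak equivalence by Lemma~\ref{le:convex}.

The map $\cB_n\to\cU_b$ has the left inverse $f\mapsto R_{1/b}f_b$, where we suppress $p$.
The two homotopies
\[
R_{1+u(t/b-1)}f_t\qquad\text{and}\qquad R_{t/b}f_{t+u(b-t)},\qquad0\leq u\leq1,
\]
have displacement tending to zero uniformly in $u$.
Together they join $f_t$ to $R_{t/b}f_b$, so this left inverse is a homotopy inverse.
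Hence $\cB_n\to\cU$ is a weak equivalence.

For the middle map, take the word on $\R^n$ from Lemma~\ref{le:slow} with $\rho=\frac12$, and replace each letter $y$ by
\[
\alpha_s(x)=x-s\,y(x)=(1-s)x+s\,(x-y(x)).
\]
Since $y$ is $\frac12$-Lipschitz, this gives a regular homotopy $w$, and $w_0=[\id]$.
The letters of $w_1$ take values in $\frac12D$.
So by Lemma~\ref{le:eval}, $f\mapsto w_1(f)$ defines a simplicial map $\cS(D)\to\cU$.
The composite $\cU\to\cS(D)\to\cU$ is homotopic to the identity through $f\mapsto w_s(f)$.

For the other composite, let $f$ be a vanishing family defined on $B(0,1+3c)$, where $c>0$.
The second formula for $\alpha_s$ shows that it maps points of $B(0,1+2c)$ into $B(0,1+2c)$.
So for large $t$, formula~\eqref{eq:eval} defines $w_s(f_{p,t})$ on $B(0,1+c)$.
These maps are local diffeomorphisms, they are injective on balls of a fixed radius, and their displacements tend to zero uniformly.
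Hence they form a vanishing family near $D$, which is the required homotopy.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{th:main}
Let $M$ be a closed manifold of any dimension.
Then $\cP(M)$ and $\cB(TM)$ are weakly equivalent simplicial groups.
Hence there is a homotopy fibre sequence
\[
\cB(TM)\longrightarrow\DD(M)\longrightarrow\Dco(M),
\]
in which $\Dco(M)$ can be replaced by $\Dbar(M)$.
\end{theorem}

\begin{proof}
We define two more functors of a compact set $A\sse M$.
A simplex of $\cB(A)$ is a smooth family $g_{y,p}\in\Diff(T_yM)$ of uniformly bounded displacement, for $y$ near $A$.
A simplex of $\cS^*(A)$ is a smooth family of embeddings
\[
f_{y,p,t}:\{v\in T_yM\mid\|v\|<c\}\to T_yM,
\]
for $y$ near $A$, $t\geq t_0$ and some $c>0$, whose displacement tends to zero uniformly in $y$ and $p$.
In both cases we identify families which agree for $y$ in a smaller neighbourhood of $A$.
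In the second case we may also decrease $c$ and increase $t_0$.

Both functors are flexible sheaves.
The gluing condition is clear.
To extend a simplex of the identity component over $M$, take a homotopy as in (S3) and substitute $u=\lambda(y)$, where $\lambda$ is a cutoff function equal to $1$ near $A$.

There are natural homomorphisms
\[
\cS(A)\longrightarrow\cS^*(A)\longleftarrow\cB(A),
\]
given by $f\mapsto\exp_y^{-1}f_{p,t}\exp_y$ and $g\mapsto R_tg_{y,p}$.
Choose a smooth triangulation of $M$.
We claim that both maps are weak equivalences when $A$ is a subcomplex.

First let $A$ be a closed simplex.
Choose a chart around $A$ in which it is convex and contains $0$, and an orthonormal trivialization of $TM$ near $A$.
The contraction $y\mapsto sy$ shows that evaluation at $y=0$ gives homotopy equivalences $\cS^*(A)\to\cS(\{0\})$ and $\cB(A)\to\cB_n$.
Under these, our two maps become those of Lemmas~\ref{le:convex} and~\ref{le:bounded}, the first up to a change of coordinates at $0$.
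So the claim holds for $A$.

In general, write $A=A'\cup\sigma$, where $\sigma$ is a simplex of top dimension in $A$ and $A'\cap\sigma=\partial\sigma$.
For each of the three flexible sheaves, the value on $A$ is the homotopy pullback of the values on $A'$ and $\sigma$ over the value on $\partial\sigma$.
The claim follows by induction on the number of simplices.

Taking $A=M$ gives weak equivalences
\[
\cP(M)\to\cS(M)\to\cS^*(M)\leftarrow\cB(TM),
\]
and Theorem~\ref{th:closure} completes the proof.
\end{proof}

For $n\neq4$, Corollary~\ref{cor:homeo} lets us replace $\Dco(M)$ by $\Homeo(M)$.
This recovers the classical description of the homotopy fibre as a space of sections.
For $n=4$, the fibre $\cB_4$ is not contractible, by Example~\ref{ex:spheres}.
Nevertheless, the space of sections does not see the smooth structure:

\begin{corollary}\label{cor:four}
Let $M$ and $N$ be homotopy equivalent closed oriented smooth $4$-manifolds.
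Then the homotopy fibres of $\DD(M)\to\Dco(M)$ and $\DD(N)\to\Dco(N)$ are weakly equivalent.
\end{corollary}

\begin{proof}
Let $\phi:M\to N$ be a smooth homotopy equivalence, and orient $N$ so that $\phi$ has degree one.
An oriented vector bundle of rank four over $M$ is determined by $w_2$, the Euler class and $p_1$~\cite{DW}.
For tangent bundles these classes are preserved by $\phi$, by Wu's formula, the invariance of the Euler characteristic, and the signature theorem.
So $\phi^*TN\cong TM$.

Bounded fibrewise diffeomorphisms pull back along smooth maps.
By parallel transport and (S2), pullback along a map homotopic to the identity is homotopic to an isomorphism.
Applying this to the two composites of $\phi$ with a homotopy inverse shows that $\cB(TN)\to\cB(\phi^*TN)\cong\cB(TM)$ is a weak equivalence.
\end{proof}

\begin{remark}
In dimension four, we have not computed the homotopy groups of $\cB_4$, and our results do not describe the inclusion $\Dbar(M)\to\Homeo(M)$.
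They show that any failure of locality for $\DD(M)\to\Homeo(M)$ comes from this inclusion.
\end{remark}

\appendix
\section{Isotopy extension with control}

The usual proof of the isotopy extension theorem cuts off a vector field.
The resulting diffeomorphism can have large displacement even if the isotopy stays uniformly close to the inclusion.
Here we use Proposition~\ref{pr:contract} to stop the error from accumulating.

\begin{theorem}\label{th:extension}
Let $A\sse W\sse M$, with $A$ compact and $W$ open.
There are a neighbourhood $A'$ of $A$ and constants $\delta',C'>0$ with the following property.
Let $P$ be a compact manifold with corners, and let $f_{p,u}:W\to M$, for $p\in P$ and $u\in[0,1]$, be a smooth family of embeddings.
Suppose that each $f_{p,0}$ is the inclusion and that $|f_{p,u}|\leq\eps$, where $0<\eps\leq\delta'$.
Then there is a smooth family $F_p\in\Diff(M)$, supported in $W$, such that:
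\begin{enumerate}
\item $F_p=f_{p,1}$ on $A'$;
\item $|F_p|\leq C'\eps$;
\item $F_p=\id$ if $f_{p,u}$ is the inclusion for all $u$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Sard's theorem and rescaling, there is a smooth $h:M\to\R$ with no critical values in $[0,10]$ such that $A\sse\{h<0\}$ and $\{h\leq10\}\sse W$.
Put $A'=\{h\leq3\}$.
Since $h^{-1}[0,10]$ is a product, there is an isotopy $c_s$ of $M$, supported in $\{0<h<9\}$, with $c_0=\id$ and
\[
c_1\{h\leq5\}\sse\{h\leq1\},\qquad c_1\{h\geq6\}\sse\{h\geq8\}.
\]

We first construct two words, which depend only on these choices.
Take $w$ from Proposition~\ref{pr:contract}, with $\kappa\operatorname{Lip}(c_1^{-1})\leq\frac12$ and with letters which change $h$ by less than $\frac12$.
Replace each letter $\alpha_s$ by $c_s\alpha_s$.
This gives a regular homotopy $z$ with $z_0=[\id]$.
For small $G$ we have $z_1(G)=w_1(c_1^{-1}Gc_1)$, and so $|z_1(G)|\leq|G|/2$.

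Choose a smooth $\lambda:M\to[0,1]$ which is $1$ on $\{h\leq5\}$ and $0$ on $\{h\geq6\}$, and put
\[
v=\prod_{j=0}^{N-1}z_{j/N}\,\big(z_{(j+\lambda)/N}\big)^{-1},
\]
with $j$ increasing from left to right.
Substituting $(j+\lambda)/N$ for $s$ adds a term of size $O(1/N)$ to the derivative of a letter.
So we can fix $N$ for which $v$ is regular.
Over $\{h<5\}$ the product telescopes to $[\id]\,z_1^{-1}$, and over $\{h>6\}$ it is $1$.
Decrease $r$ so that $h$ varies by less than $\frac12$ on sets of diameter at most $r$.
Then all letters of $v$ take values in the compact set $\{h\leq9\}\sse W$.
By Lemma~\ref{le:eval}, each small smooth embedding $f:W\to M$ gives a diffeomorphism $v(f)$ of $M$, with $|v(f)|\leq C_v|f|$ for a constant $C_v$.

For such an $f$ and a small diffeomorphism $G$ of $M$, define
\[
\Phi(f,G)=v(f)\circ z_1(G).
\]
This preserves smooth families, and
\begin{equation}\label{eq:gain}
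|\Phi(f,G)|\leq C_v|f|+\tfrac12|G|.
\end{equation}
We claim that there is a $\delta_1>0$ such that the following holds when $|f|,|G|<\delta_1$:
\begin{quote}
if $G=f$ on $\{h\leq2\}$ and $G=\id$ on $\{h\geq7\}$, then $\Phi(f,G)=f$ on $\{h\leq3\}$ and $\Phi(f,G)=\id$ on $\{h\geq7\}$.
\end{quote}
To see this, compute at $x$ using~\eqref{eq:eval} over $B(x,r/2)$.
If $h(x)\geq7$, the letters of $z_1$ take values in $\{h\geq8\}$, where $G$ is the identity, and $v$ is $1$.
So $x$ is fixed.
If $h(x)\leq3$, the letters of $z_1$ take values in $\{h\leq1\}$, where $G^{\pm1}=f^{\pm1}$ for small $\delta_1$.
Since $v=[\id]\,z_1^{-1}$ on this ball, all factors cancel except $f$.
This proves the claim.

Put $C'=2C_v+1$, and choose $\delta'>0$ with $(C'+1)\delta'<\delta_1$.
Given the family $f_{p,u}$, choose a subdivision $0=u_0<\dots<u_l=1$.
By compactness, if it is fine enough then the maps $g^i_p=f_{p,u_i}^{-1}f_{p,u_{i+1}}$ are defined on $\{h\leq4\}$ and are as $C^1$-close to the inclusion as we like.
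Let $\chi$ be a fixed cutoff function which is $1$ on $\{h\leq2\}$ and $0$ on $\{h\geq3\}$, and put
\[
\tilde g^i_p(x)=\pi\big(x+\chi(x)(g^i_p(x)-x)\big).
\]
For a fine enough subdivision, these are diffeomorphisms of $M$ of displacement at most $\eps$ which map $\{h\leq2\}$ into $\{h\leq3\}$.
They are the identity on $\{h\geq3\}$.

Now define $F^0_p=\id$ and
\[
F^{i+1}_p=\Phi\big(f_{p,u_{i+1}},\,F^i_p\,\tilde g^i_p\big).
\]
We show by induction that $F^i_p=f_{p,u_i}$ on $\{h\leq3\}$, that $F^i_p=\id$ on $\{h\geq7\}$, and that $|F^i_p|\leq C'\eps$.
If this holds for $i$, then $G=F^i_p\tilde g^i_p$ equals $f_{p,u_{i+1}}$ on $\{h\leq2\}$ and the identity on $\{h\geq7\}$, and $|G|\leq(C'+1)\eps<\delta_1$.
So the claim gives the first two statements for $i+1$, and~\eqref{eq:gain} gives
\[
|F^{i+1}_p|\leq C_v\eps+\tfrac12(C'+1)\eps=C'\eps.
\]
The number of steps depends on the family, but this bound does not.

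Thus $F_p=F^l_p$ satisfies (1) and (2).
If $f_{p,u}$ is the inclusion for all $u$, then every $\tilde g^i_p$ and every $F^i_p$ is the identity, which gives (3).
\end{proof}

\begin{thebibliography}{HTW}

\bibitem[BL]{BL} D.~Burghelea and R.~Lashof, \emph{The homotopy type of the space of diffeomorphisms. I}, Trans. Amer. Math. Soc. \textbf{196} (1974), 1--36.

\bibitem[Ce]{Ce} A.~V.~\v{C}ernavski\u{\i}, \emph{Local contractibility of the group of homeomorphisms of a manifold}, Mat. Sb. \textbf{79} (1969), 307--356.

\bibitem[CSW]{CSW} J.~D.~Christensen, G.~Sinnamon and E.~Wu, \emph{The $D$-topology for diffeological spaces}, Pacific J. Math. \textbf{272} (2014), 87--110; arXiv:1302.2935.

\bibitem[CW]{CW} J.~D.~Christensen and E.~Wu, \emph{The homotopy theory of diffeological spaces}, New York J. Math. \textbf{20} (2014), 1269--1303.

\bibitem[DW]{DW} A.~Dold and H.~Whitney, \emph{Classification of oriented sphere bundles over a $4$-complex}, Ann. of Math. \textbf{69} (1959), 667--677.

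\bibitem[EK]{EK} R.~D.~Edwards and R.~C.~Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. \textbf{93} (1971), 63--88.

\bibitem[EM]{EM} Y.~Eliashberg and N.~Mishachev, \emph{Wrinkling of smooth mappings and its applications. I}, Invent. Math. \textbf{130} (1997), 345--369.

\bibitem[Ga]{Ga} D.~B.~Gauld, \emph{Local contractibility of spaces of homeomorphisms}, Compositio Math. \textbf{32} (1976), 3--11.

\bibitem[GH]{GH} R.~Geoghegan and W.~E.~Haver, \emph{On the space of piecewise linear homeomorphisms of a manifold}, Proc. Amer. Math. Soc. \textbf{55} (1976), 145--151.

\bibitem[Gr]{Gr} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[HTW]{HTW} C.~B.~Hughes, L.~R.~Taylor and E.~B.~Williams, \emph{Bundle theories for topological manifolds}, Trans. Amer. Math. Soc. \textbf{319} (1990), 1--65.

\bibitem[KS]{KS} R.~C.~Kirby and L.~C.~Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton, 1977.

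\bibitem[May]{May} J.~P.~May, \emph{Simplicial objects in algebraic topology}, Van Nostrand, 1967.

\bibitem[Mi]{Mi} J.~Milnor, \emph{On manifolds homeomorphic to the $7$-sphere}, Ann. of Math. \textbf{64} (1956), 399--405.

\bibitem[Mu]{Mu} S.~M\"uller, \emph{Uniform approximation of homeomorphisms by diffeomorphisms}, Topology Appl. \textbf{178} (2014), 315--319; arXiv:0901.1002.

\bibitem[Mun]{Mun} J.~Munkres, \emph{Obstructions to the smoothing of piecewise-differentiable homeomorphisms}, Ann. of Math. \textbf{72} (1960), 521--554.

\bibitem[Ru]{Ru} D.~Ruberman, \emph{An obstruction to smooth isotopy in dimension $4$}, Math. Res. Lett. \textbf{5} (1998), 743--758.

\bibitem[Si]{Si} L.~C.~Siebenmann, \emph{Deformation of homeomorphisms on stratified sets}, Comment. Math. Helv. \textbf{47} (1972), 123--163.

\bibitem[Wa]{Wa} T.~Watanabe, \emph{Some exotic nontrivial elements of the rational homotopy groups of $\mathrm{Diff}(S^4)$}, arXiv:1812.02448.

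\bibitem[WW]{WW} M.~Weiss and B.~Williams, \emph{Automorphisms of manifolds and algebraic $K$-theory. I}, $K$-Theory \textbf{1} (1988), 575--626.

\end{thebibliography}

\end{document}
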